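\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{assumption}[Theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\err}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Non-uniqueness of invariant measures and chaos\\ for the stochastic damped Schr\"odinger equation}
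\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the defocusing cubic Schr\"odinger equation in $\R^2$, with linear damping and a smooth additive noise which is white in time, may have more than one invariant measure. For every value of the damping, we construct a symmetric noise for which there are a symmetric ergodic measure with a positive Lyapunov exponent and a second ergodic measure which breaks the symmetry. Both conclusions follow from a criterion involving the linearized flow on a single finite time interval.
\end{abstract}

\noindent{\em Mathematics Subject Classification:} 35Q55, 60H15, 37L40, 37H15.

\noindent{\em Keywords:} Invariant measures, stochastic Schr\"odinger equation, non-uniqueness, Lyapunov exponent, symmetry breaking, Girsanov theorem, modulated energy.

\section{Introduction}

This paper is concerned with the number of invariant measures of the equation
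\begin{equation}\label{nls}
du+(\lambda u-i\Delta u+i|u|^2u)\,dt=\Phi\,dW_t,\qquad x\in\R^2,
\end{equation}
where $\lambda>0$. Ekren, Kukavica, and Ziane \cite{EKZ}, who write the equation for $\bar u$, proved that an ergodic invariant measure exists whenever $\Phi$ is Hilbert--Schmidt with values in $H^1$. Our main result is that this measure need not be unique. We also show that the dynamics may be chaotic, in the sense that an invariant measure has a positive top Lyapunov exponent. We are not aware of an earlier example of either phenomenon for \eqref{nls}.

The known results for the Schr\"odinger equation all assert uniqueness. Debussche and Odasso \cite{DO} proved it on an interval, and Nersesyan and Pan \cite{NP} on the line (among measures on $H^2$), when sufficiently many modes are forced. Liu, Lu, and Shi \cite{LLS1} treated the three-dimensional torus with a saturating noise of finite rank. In $\R^2$ and $\R^3$, Brze\'zniak, Ferrario, and Zanella \cite{BFZ} obtained uniqueness with no nondegeneracy condition, provided that $\lambda$ is large in terms of $\Phi$; see \cite{NS} for rates of mixing. Our theorem shows that the largeness condition in \cite{BFZ} cannot be removed. For our noise, the number of invariant measures therefore changes as the damping decreases.

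Hairer and Mattingly \cite{HM} suggested that a degenerate noise may lead to several invariant measures through the instability of an invariant subspace. This was confirmed for finite-dimensional systems in \cite{CH,BBP,HS}, and \cite{FS} gives an abstract theory in infinite dimensions. Very recently, Liu, Liu, and Shi \cite{LLS2} proved non-uniqueness and the positivity of a transverse exponent for the Navier--Stokes equations on the torus forced on one Fourier shell. In that setting, the dynamics on the invariant subspace is an Ornstein--Uhlenbeck process, and a quadratic invariant controls the relevant tangent vectors by finitely many modes. A positive exponent for the Navier--Stokes equations on the torus with a steady force and a weak noise was obtained in \cite{LLLZ}.

Two new difficulties arise for \eqref{nls}. The dynamics on our invariant subspace is itself strongly nonlinear. More seriously, a tangent vector may escape to spatial infinity or to high frequencies, where it is no longer amplified. Since Gaussian noise eventually produces every unfavorable event, large growth over a finite time does not by itself give a lower bound for the exponent.

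We overcome the second difficulty by proving that the logarithmic growth of the linearized flow is almost \emph{super}additive, with a defect of order $n^{2/3}$ over time $n$ (Lemma~\ref{L.super}). A short perturbation of the solution turns the vector amplified in the past toward the direction which is amplified in the future. The use of noise to glue blocks of a cocycle appears in \cite{FGQ}, and its use to seed an unstable direction at a polynomial cost appears in \cite{HS,LLS2}. Here, however, a change of the noise also changes the whole future of the solution. We reduce this change to size $e^{-Cn}$ by a Girsanov shift, of the kind used in coupling arguments such as \cite{DO}. The cost is subexponential because the spectrum of the noise decays slightly faster than any power.

To deal with the first difficulty, we place the main part of the noise on a large ring, from which it emits a fast outgoing wave proportional to $\sin q\theta$. Among functions with its symmetry, this wave lies in the lowest angular mode, and we control it by a modulated energy (cf.~\cite{LZ}). On the other hand, it is unstable to perturbations proportional to $\cos q\theta$. This is the cross-phase modulational instability of \cite{BZ} for the two components $e^{\pm iq\theta}$.

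Section~\ref{sec3} contains the main theorem and reduces it to a finite-time criterion and an amplification lemma. Section~\ref{sec4} provides uniform bounds. We prove the almost superadditivity in Section~\ref{sec5} and complete the proof of the criterion in Section~\ref{sec6}. The amplification lemma is proven in Section~\ref{sec7}.

\section{Notations}\label{sec2}

We write $\|f\|$ for the norm of $L^2=L^2(\R^2;\mathbb C)$, and we set $(f,g)=\int f\bar g$, $\omega(f,g)=\im(f,g)$, and $\jp x=(1+|x|^2)^{1/2}$. Unless stated otherwise, $C$, $c$, and the constants in $\lesssim$ are absolute. For $N\ge1$, let
\[
m(N)=\exp\bigl((\log N)^{3/2}\bigr).
\]
We use the norms
\[
\|f\|_\Sigma=\|f\|_{H^1}+\|xf\|,\qquad \|f\|_m=\|m(\jp D)f\|,\qquad
\|f\|_Y=\|f\|_m+\sup_{j\in\N}e^{-j^3}\||x|^jf\|,
\]
where $D=-i\nabla$, and the quantities
\[
\Lambda(f)=2+\|f\|_\Sigma+\log_+\|f\|_m,\qquad \rho(f)=\log\bigl(\|f\|_Y/\|f\|\bigr)\ge0 .
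\]
Elementary calculus gives
\begin{equation}\label{weight}
m(\jp{\xi+\eta})\lesssim m(\jp\xi)\jp\eta\ \text{ for }|\eta|\le|\xi|,\qquad
m(32N)\lesssim N^{1/100}m(N),\qquad N^j\le e^{4j^3/27}m(N).
\end{equation}
In particular, $\|fg\|_m\lesssim\|f\|_m\|g\|_m$. Interpolating between $L^2$ and the norms of order $j=2+\lceil\rho(f)^{1/3}\rceil$, we get
\begin{equation}\label{local}
\|f\|_{H^2}+\|xf\|\lesssim\exp\bigl(C\rho(f)^{2/3}\bigr)\|f\|.
\end{equation}
Cutting frequencies at $N\ge2$ yields the Brezis--Gallouet type inequality
\begin{equation}\label{BG}
\|f\|_{L^\infty}\lesssim(\log N)^{1/2}\|f\|_{H^1}+N^{-1}\|\nabla f\|_{L^\infty},
\end{equation}
and thus $\|f\|_{L^\infty}^2\lesssim\Lambda(f)^3$.

Let $(r,\theta)$ be the polar coordinates, and fix an integer $q\ge2$. Denote by $L^2_+$ the closed span of the functions $F(r)\sin jq\theta$ with $j$ odd, and by $L^2_-$ that of the functions $F(r)\cos jq\theta$ with $j$ odd. The elements of $L^2_+$ are called \emph{symmetric}. Let $\DD$ be the group of order $4q$ generated by $\theta\mapsto\theta+\pi/q$ and $\theta\mapsto-\theta$. Every element of $\DD$ acts on each of $L^2_\pm$ as multiplication by a sign.

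\section{The Schr\"odinger equation}\label{sec3}

By \cite{DD} (see also \cite{EKZ}), if $\Phi$ is Hilbert--Schmidt with values in $H^1$, then \eqref{nls} is globally well-posed in $H^1$ and defines a Feller semigroup. We work with the following class of noises.

\begin{assumption}\label{A}
i) We have $0<\lambda\le1/100$ and
\[
\Phi\,dW=\phi\,d\beta^0+\Phi_0\,dW^+,\qquad \Phi_0=\varepsilon_0\jp x^{-4}\jp D^{-2}m(\jp D)^{-1}.
\]
Here $\phi\in L^2_+$, $0<\varepsilon_0\le1$, $\beta^0$ is a complex Brownian motion with $\E|\beta^0_t|^2=t$, and $W^+$ is an independent cylindrical Wiener process on the real Hilbert space $L^2_+$.\\
ii) A nonempty finite set $\cE$ of unit vectors in $L^2_-$ is given.\\
iii) The number $\Theta$ exceeds a large absolute constant and bounds $q$, $1/\lambda$, $1/\varepsilon_0$, $\#\cE$, $\|\phi\|_Y$, and $\|f\|_Y$ for $f\in\cE$.
\end{assumption}

By \eqref{weight}, the Hilbert--Schmidt norms of $\Phi_0$ with respect to $\|\cdot\|_m$ and $\|\cdot\|_\Sigma$ are $O(\varepsilon_0)$. By uniqueness of solutions, the spaces $L^2_+$ and $L^2_+\oplus L^2_-$ are preserved by the flow. A \emph{symmetric solution} is a solution whose initial datum, possibly random, belongs to $L^2_+$ and has finite $\Lambda$.

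\subsection{The linearized flow}

For a path $v$, let $J_{s,t}=J_{s,t}[v]$ be the real-linear map $w(s)\mapsto w(t)$ associated with
\begin{equation}\label{lin}
i\partial_tw+\Delta w=2|v|^2w+v^2\bar w .
\end{equation}
We allow $t<s$. The linearization of \eqref{nls} along $v$ is $e^{-\lambda(t-s)}J_{s,t}$. The maps $J_{s,t}$ preserve $\omega$, and they preserve $L^2_-$ when $v$ is symmetric. Also,
\begin{equation}\label{mass}
\frac d{dt}\|w\|^2=2\im\int v^2\bar w^2 .
\end{equation}
For a path on $[0,n]$, we put
\[
\cG(v)=\int_0^n(1+\|v\|_{L^\infty}^2)\,dt,\qquad Z(v)=\Theta+n+\sup_{[0,n]}(\|v\|_\Sigma+\|v\|_m),
\]
so that $\|J_{s,t}\|\le e^{\cG(v)}$. The \emph{top Lyapunov exponent} of an ergodic measure $\mu$ with $\int\|v\|^2_{L^\infty}d\mu<\infty$ is the almost sure limit of $t^{-1}\log\|e^{-\lambda t}J_{0,t}\|_{L^2\to L^2}$ along the stationary solution. It exists and is constant by Kingman's theorem. We measure the growth over a finite time by
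\[
X(s,t)=\log\min\Bigl\{\max_{f\in\cE}\|J_{s,t}f\|,\ \max_{f\in\cE}\|J_{t,s}f\|\Bigr\}.
\]

\begin{definition}
Let $t_*(u_0)=\lceil\Theta^2\Lambda(u_0)\rceil$. A \emph{relaxed solution} is a process $v(t_0+\cdot)$, where $v$ is a symmetric solution with a deterministic initial datum $v_0$ and $t_0\ge t_*(v_0)$.
\end{definition}

\subsection{Main results concerning the Schr\"odinger equation}

\begin{Theorem}\label{T.main}
Let $\lambda>0$ and $K>0$ be arbitrary. There exist $q$ and an operator $\Phi$ with range in $L^2_+$, which is Hilbert--Schmidt with values in $H^s(\R^2)$ for every $s$, such that \eqref{nls} has two ergodic invariant probability measures $\mu_+$ and $\mu_-$ on $H^1(\R^2)$ with
\[
\mu_+(L^2_+)=1,\qquad\mu_-(L^2_+)=0 .
\]
Both are carried by $\bigcap_sH^s$, and the top Lyapunov exponent of $\mu_+$ is at least $K$.
\end{Theorem}

The proof rests on the next two statements. The first one applies to an arbitrary profile $\phi$.

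\begin{Theorem}[Finite-time criterion]\label{T.crit}
There is an absolute constant $C_*$ with the following property. Let Assumptions~\ref{A} hold. Suppose that, for some $T_0\in\N$ and $M\ge1$, every relaxed solution satisfies
\begin{equation}\label{crit}
\E\|v(0)\|_{L^\infty}^2\le M,\qquad
\E\max\{X(0,T_0),0\}\ge T_0+C_*\bigl((MT_0)^{2/3}+(\log(\Theta T_0))^{9/4}\bigr).
\end{equation}
Then there are ergodic invariant measures $\mu_\pm$, carried by $\{\Lambda<\infty\}$, such that $\mu_+(L^2_+)=1$, $\mu_-(L^2_+)=0$, and the top Lyapunov exponent of $\mu_+$ is at least $1-\lambda$.
\end{Theorem}

\begin{Lemma}[Amplification]\label{L.amp}
For every sufficiently large integer $L$, there are $q$, $\phi$, $\varepsilon_0$, and $\cE$ satisfying Assumptions~\ref{A} with $\lambda=L^{-4}$ and $\Theta=\exp((\log L)^2)$, such that every relaxed solution satisfies
\[
\E\|v(0)\|^2_{L^\infty}\le L^{1/9},\qquad \PP\bigl(X(0,L)\ge10L\bigr)\ge1/2 .
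\]
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{T.main}]
For large $L$, Lemma~\ref{L.amp} gives \eqref{crit} with $T_0=L$ and $M=L^{1/9}$. Theorem~\ref{T.crit} then provides the two measures for the damping $L^{-4}$, with an exponent at least $1/2$. Under the scaling $u\mapsto su(s^2t,sx)$, the form of the equation and the spaces $L^2_\pm$ are preserved, while the damping and the exponent are multiplied by $s^2$. We take $s^2=\lambda L^4$, with $L$ so large that $\lambda L^4\ge2K$.
\end{proof}

\begin{Remark}
The noise has infinite rank, and its range is dense in $L^2_+$. We make no claim for noises of finite rank, nor about chaos for noises without a symmetry.
\end{Remark}

\section{Uniform bounds}\label{sec4}

We start with a nonlinear smoothing estimate, in the spirit of \cite{Bo,G}.

\begin{Lemma}\label{L.smooth}
Let $|I|\le1$ and $N_0\ge16$, and put $[f]=\sup_I\bigl(N_0^{-1/9}\|f\|_m+m(2N_0)\|f\|\bigr)$. Then
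\[
\Bigl\|\int_Ie^{-it\Delta}(|u|^2u)\,dt\Bigr\|_m\lesssim[u]\sup_I\|u\|_\Sigma^2,\qquad
\Bigl\|\int_Ie^{-it\Delta}(Vw)\,dt\Bigr\|_m\lesssim[w]\sup_I\bigl(\|V\|_m+\|\jp x^{1/4}V\|_{L^{16/3}}\bigr).
\]
\end{Lemma}

\begin{proof}
For dyadic $N\ge1$, let $P_N=\one_{N\le\jp D<2N}$. We use the Strichartz estimate $\|e^{it\Delta}f\|_{L^4_{t,x}}\lesssim\|f\|$ and the local smoothing estimate $\|\jp x^{-1}P_Ne^{it\Delta}f\|_{L^2(I\times\R^2)}\lesssim N^{-1/2}\|f\|$ (see \cite{KPV}). H\"older's inequality gives $\|\jp x^{-1/4}P_Ne^{it\Delta}f\|_{L^{16/5}(I\times\R^2)}\lesssim N^{-1/8}\|f\|$. By duality,
\begin{equation}\label{dual}
\Bigl\|P_N\int_Ie^{-it\Delta}F\,dt\Bigr\|\lesssim N^{-1/8}\sup_I\|\jp x^{1/4}F\|_{L^{16/11}} .
\end{equation}
Write $u=u_l+u_h$, where $u_l$ is obtained by a smooth frequency cutoff which equals $1$ for $|\xi|\le N/16$ and $0$ for $|\xi|\ge N/8$. For $N=1$, take $u_l=0$. Then $P_N(|u_l|^2u_l)=0$, and the rest of $|u|^2u$ is $O((|u|^2+|u_l|^2)|u_h|)$. Note that
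\[
\|\jp x^{1/4}|u|^2\|_{L^{16/3}}\le\|\jp xu\|^{1/4}\|u\|_{L^{28}}^{7/4}\lesssim\|u\|^2_\Sigma ,
\]
and the same bound holds for $u_l$. So for this remainder, the right side of \eqref{dual} is $\lesssim N^{-1/8}\sup\|u\|_\Sigma^2\sup\|u_h\|$. We multiply by $m(2N)$ and sum, using $\|u_h\|\le\|u\|$ for $N\le N_0$, and $\|u_h\|\le\|u\|_m/m(N/16)$ together with \eqref{weight} for $N>N_0$. This proves the first estimate.

The terms $P_N(Vw_h)$ are treated in the same way. By \eqref{weight} and Young's inequality, the sum of the terms $P_N(Vw_l)$ has norm $\lesssim\|V\|_m\|w\|_{H^3}\lesssim\|V\|_m[w]$.
\end{proof}

\begin{Lemma}\label{L.mom}
Let $u$ solve \eqref{nls} with a deterministic datum $u_0$ such that $\Lambda(u_0)<\infty$. Put $\Theta_t=\Theta$ for $t\ge t_*(u_0)$ and $\Theta_t=\Theta\Lambda(u_0)$ otherwise. Then $\E\sup_{[t,t+1]}\Lambda(u)^p\le C_p\Theta_t^{Cp}$ for all $p\ge1$. Moreover, for $t\ge t_*(u_0)$ and $y\ge1$,
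\begin{equation}\label{tail}
\PP\Bigl(\sup_{[t,t+1]}(\|u\|_\Sigma+\|u\|_m)>m\bigl((\Theta y)^C\bigr)\Bigr)\le\frac1y .
\end{equation}
\end{Lemma}

\begin{proof}
By It\^o's formula, the functional $E=\|u\|_{H^1}^2+\frac12\|u\|_{L^4}^4+\frac14\lambda^2\|xu\|^2$ has drift at most $-\lambda E+\Theta^C(1+E^{1/2})$, and its quadratic variation has density at most $\Theta^C(1+E^{3/2})$. Applying It\^o's formula to powers of $E$ and using the Burkholder--Davis--Gundy inequality, we get
\[
\E\sigma_j^p\le C_p\Theta^{Cp}\bigl(1+e^{-c\lambda j}\Lambda(u_0)^{2p}\bigr),\qquad\sigma_j=2+\sup_{[j,j+1]}\|u\|_\Sigma .
\]
Let $\zeta_j$ be the supremum over $[j,j+1]$ of the norm $\|\cdot\|_m$ of the stochastic convolution started at time $j$, so that $\E\zeta_j\lesssim\Theta$. We apply Lemma~\ref{L.smooth} in Duhamel's formula with $N_0=(C\sigma_j^2/\lambda)^9$. With $b_j=2\zeta_j+m((\Theta\sigma_j)^C)$, this gives
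\[
\sup_{[j,j+1]}\|u\|_m\le2\|u(j)\|_m+b_j,\qquad\|u(j+1)\|_m\le e^{-\lambda/2}\|u(j)\|_m+b_j .
\]
To justify the absorption, one first replaces $m$ by $\min\{m,m_0\}$, for which the proof of the first estimate in Lemma~\ref{L.smooth} is unchanged, and then lets $m_0\to\infty$.

Let $j\le t+1$. If $t\ge t_*$, then $\Lambda(u_0)\le t\le(1+j)(2+t-j)$. Hence $\E\sigma_j\le\Theta_t^C(2+t-j)^2$ for every $t$. By Markov's inequality, with probability at least $1-1/y$ we have $\sigma_j+\zeta_j\le\Theta_t^Cy(2+t-j)^4$ for all such $j$. On this event, summing the recursion yields
\[
\sup_{[t,t+1]}\|u\|_m\le Ce^{-\lambda t/2}\|u_0\|_m+m\bigl((\Theta_ty)^C\bigr).
\]
Both assertions follow.
\end{proof}

A function with $\|f\|_\Sigma+\|f\|_m\le Z$ satisfies $|f(x)|\lesssim Z\jp x^{-1/2}$, by Agmon's inequality on unit balls. The next lemma therefore applies to potentials which are quadratic in such functions.

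\begin{Lemma}\label{L.tan}
Let $n\in\N$ and $Z\ge n+2$. Suppose that $i\partial_tw+\Delta w=V_1w+V_2\bar w$ on $[0,n]$, where $V_1$ is real and $\|V_i\|_m+\|\jp x^{1/4}V_i\|_{L^{16/3}\cap L^\infty}\lesssim Z^2$. Then
\[
\sup_{[0,n]}\|w\|_Y\le m(Z^C)\Bigl(\|w(0)\|_Y+\sup_{[0,n]}\|w\|\Bigr).
\]
The same holds with $w(n)$ in place of $w(0)$.
\end{Lemma}

\begin{proof}
Assume that $\|w(0)\|_Y<\infty$. Then $w$ stays in the Schwartz class, and $\|w\|_m$ stays finite by the algebra property. Lemma~\ref{L.smooth} with $N_0=Z^C$, summed over $n$ unit intervals, gives
\begin{equation}\label{tan1}
\sup\|w\|_m\le2\|w(0)\|_m+m(Z^C)\sup\|w\| .
\end{equation}
Fix $j\in\N$. Let $r_0=(jZ)^C$ be so large that $8j^3r_0^{-2}\le1/n$, and that $|V_2|\le1/n$ for $|x|\ge r_0$. Put $\varrho=(r_0^2+|x|^2)^{1/2}$ and $a_l=\|\varrho^{j-l}\partial^lw\|$, where $\partial$ is either partial derivative. Integration by parts gives $a_l^2\le a_{l-1}a_{l+1}+2jr_0^{-2}a_{l-1}a_l$ for $0<l<j$. So the ratios $a_l/a_{l-1}$ decrease by at most $2jr_0^{-2}$ at each step, and
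\[
a_1\le a_0^{1-1/j}\|w\|_{H^j}^{1/j}+2j^2r_0^{-2}a_0 .
\]
The weighted $L^2$ identity now yields
\[
\frac{da_0}{dt}\le2j\|\varrho^{j-1}\nabla w\|+\|V_2\varrho^jw\|\le\frac3na_0+(4jn)^j\|w\|_{H^j}+(jZ)^{Cj}\|w\| .
\]
Splitting the plane at $|x|=jr_0$, we see that $a_0(0)\le e\||x|^jw(0)\|+(jZ)^{Cj}\|w(0)\|$. By Gronwall's lemma and \eqref{weight},
\[
\sup\||x|^jw\|\lesssim\||x|^jw(0)\|+(jZ)^{Cj}e^{4j^3/27}\sup\|w\|_m .
\]
Since $\sup_j(jZ)^{Cj}e^{-23j^3/27}\le m(Z^{C'})$, the lemma follows from \eqref{tan1}. The equation is reversible, which gives the last assertion.
\end{proof}

\section{An almost superadditivity result}\label{sec5}

In this section, $v$ is any symmetric solution. Fix $n\in\N$, $Z\ge\Theta+n$, and $G\ge n$. A continuous path $v^0\colon[0,n]\to H^2\cap L^2_+$ is called \emph{tame} if $Z(v^0)\le Z$ and $\cG(v^0)\le G$. We put
\[
\Upsilon=G^{2/3}+(\log Z)^{3/2},
\]
and we measure the distance between paths in $L^\infty([0,n]\times\R^2)$. By Duhamel's formula,
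\begin{equation}\label{stab}
\|J_{s,t}[v^0]-J_{s,t}[v^1]\|\le e^{CG}\dist(v^0,v^1)\qquad\text{if $v^0$ is tame and }\dist(v^0,v^1)\le1 .
\end{equation}
The first lemma says that a set of paths is unlikely if most small perturbations from a fixed family move its elements out of the set.

\begin{Lemma}\label{L.anti}
Let $H\ge Z$. Let $h=(h_1,h_2)$ be a pair of deterministic $C^1$ paths in $L^2_+$ such that $h_i(0)=0$ and
\[
\|\jp x^4h_i\|_m+\|\jp x^4\Delta h_i\|_m+\|\jp x^4\partial_th_i\|_m\le H .
\]
Let $\cB$ be a set of tame paths, and let $\vartheta,C_1>0$. Suppose that for each $v^0\in\cB$ there is a smooth real function $F$ on $[-H^{-2},H^{-2}]^2$ with the following properties.\\
i) Its derivatives of order $5$ are bounded by $H$, and one of its derivatives of order at most $4$ has modulus at least $1/H$ at the origin.\\
ii) If $\eta\le1$ and $\dist(v^0+\delta\cdot h,\cB)<\eta$, then $|F(\delta)|\le H(\vartheta+e^{C_1G}\eta)$.\\
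If $\vartheta\le H^{-C}\exp(-CG^{2/3})$, where $C$ depends only on $C_1$, then $\PP(v\in\cB)\le1/H$.
\end{Lemma}

\begin{proof}
Let $N\ge10$, to be chosen below, and put $r=H^{-10}N^{-2}$.

{\it Step 1: A shift of the noise.} Fix $\delta\in[0,r]^2$. The process $\tilde v=v-\delta\cdot h$ solves \eqref{nls} with the additional force
\[
p=-(\partial_t-i\Delta+\lambda)(\delta\cdot h)+i(|\tilde v|^2\tilde v-|v|^2v).
\]
Every term of $p$ contains a factor $\delta\cdot h$. Thus $\|\jp x^4p\|_m\lesssim rH^3$ at the times when $\|v\|_m\le Z$. Define
\[
p_N=\one_{\{\|v(t)\|_m\le Z\}}\,\jp x^{-4}\,\one_{\jp D\le N}\,(\jp x^4p).
\]
Then $p_N=\Phi_0b$, where $b$ is adapted, takes values in $L^2_+$, and satisfies $\|b\|\lesssim rH^4N^2$. Let $v'$ be the solution with the same initial datum as $v$, in which $W^+$ is replaced by $W^++\int b\,dt$. By Girsanov's theorem and Pinsker's inequality, the laws of $v$ and $v'$ differ in total variation by at most $CrH^5N^2\le1/(2H)$.

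Suppose that $v$ is tame. Then $y=v'-\tilde v$ starts from zero and solves an equation without noise, with a force of size $\|p_N-p\|_{H^2}\lesssim N^2/m(N)$. As long as $\|y\|_{H^2}\le1$, Moser's and Agmon's inequalities give
\[
\frac d{dt}\|y\|\lesssim(1+\|v\|^2_{L^\infty})\|y\|+\frac{N^2}{m(N)},\qquad
\frac d{dt}\|y\|_{H^2}\lesssim(1+\|v\|^2_{L^\infty})\|y\|_{H^2}+H^2\|y\|+\frac{N^2}{m(N)} .
\]
Hence $\dist(v'+\delta\cdot h,v)<\eta:=e^{CG}H^CN^2/m(N)$, provided that $\eta$ is small. We choose $\log N=C'(G+\log H)^{2/3}$ with $C'$ so large that $4e^{C_1G}\eta\le r^5$. It follows that
\begin{equation}\label{shift}
\PP(v\in\cB)\le\PP\bigl(\dist(v'+\delta\cdot h,\cB)<\eta\bigr)\le\PP\bigl(\dist(v+\delta\cdot h,\cB)<\eta\bigr)+\frac1{2H}.
\end{equation}

{\it Step 2: Averaging in $\delta$.} Fix a realization of $v$, and let $S$ be the set of $\delta\in[0,r]^2$ such that $\dist(v+\delta\cdot h,\cB)<\eta$. Suppose that $S$ contains a point $\delta^0$. Choose $v^0\in\cB$ at distance less than $\eta$ from $v+\delta^0\cdot h$, and let $F$ be the corresponding function. For $\delta\in S$, we have $\dist(v^0+(\delta-\delta^0)\cdot h,\cB)<2\eta$. The condition on $\vartheta$ ensures that $\vartheta\le r^5/2$, and so $|F(\delta-\delta^0)|\le Hr^5$.

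Let $P$ be the Taylor polynomial of $F$ of degree $4$. Then $|P|\lesssim Hr^5$ on $S-\delta^0$, whereas $\sup_{[-r,r]^2}|P|\gtrsim r^4/H$. The Remez inequality \cite{BG} states that, for a polynomial of degree at most $4$ on a square, the set $\{|P|\le t\sup|P|\}$ has relative measure $O(t^{1/4})$. Thus $|S|\lesssim r^2(H^2r)^{1/4}$, and $|S|\le r^2/(2H)$. Averaging \eqref{shift} over $\delta$ completes the proof.
\end{proof}

The perturbations are built from the real symmetric functions
\[
f_\epsilon=e^{\epsilon^4\Delta}\bigl(\operatorname{sgn}(\sin q\theta)\one_{|x|\le2/\epsilon}\bigr),\qquad0<\epsilon\le1/4 .
\]
They satisfy $|f_\epsilon|\le1$ and $\|\jp x^4\nabla^jf_\epsilon\|_m\le m(\epsilon^{-C})$ for $j\le2$. Let $\Omega_\epsilon$ be the set of points with $|x|\le1/\epsilon$ whose distance from the lines $\sin q\theta=0$ is at least $\epsilon$. On this set, $|f_\epsilon|\ge1-8\epsilon^2$. We also fix $\alpha\in C_c^\infty((0,1);[0,1])$ which equals $1$ on $[1/4,3/4]$, and we write $T(f)w=2|f|^2w+f^2\bar w$.

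We first show that a given vector is unlikely to lose much of the growth which it has achieved.

\begin{Lemma}\label{L.loss}
Let $f\in L^2_-$ be a deterministic unit vector, and let $w(t)=J_{0,t}f$. Then
\[
\PP\Bigl(v\text{ is tame},\ \|w(n)\|\le e^{-C\Upsilon}\sup_{[0,n]}\|w\|\Bigr)\le1/Z .
\]
The same holds with the roles of the times $0$ and $n$ interchanged.
\end{Lemma}

\begin{proof}
Consider a path $v^0$ in the event, and let $w_*=\sup\|w\|$. By \eqref{mass}, we have $\int_0^n\|v^0w\|^2dt\ge\frac38w_*^2$. The function $v^0$ vanishes where $\sin q\theta=0$, so $|v^0|\lesssim Z\epsilon^{1/2}$ outside $\Omega_\epsilon$. With $\epsilon=Z^{-4}$, we get $|v^0|^2\le CZ^2f_\epsilon^2+1/(8n)$, and thus $\int_0^n\|f_\epsilon w\|^2dt\gtrsim Z^{-2}w_*^2$.

Let $\tau=1/\lceil Z^6\rceil$, and consider the intervals $[s,s+\tau]\subset[0,n]$ with $s\in\frac\tau2\mathbb Z$. On each of them, $\|w\|$ varies by at most a factor of $2$. For at least one of them, with $\alpha_s(t)=\alpha((t-s)/\tau)$,
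\begin{equation}\label{active}
\int\alpha_s^2\|f_\epsilon w\|^2dt\gtrsim\tau Z^{-3}w_*^2 .
\end{equation}
In particular, $\|w(s)\|\ge Z^{-2}w_*$, and so $\|w(n)\|\le\vartheta\|w(s)\|$ with $\vartheta=Z^2e^{-C\Upsilon}$. Let $\cB_s$ be the set of paths in the event for which \eqref{active} holds.

We apply Lemma~\ref{L.anti} to $\cB_s$ with $h_1=\alpha_sf_\epsilon$, $h_2=0$, and $H=m(Z^{C'})$. Let $w_\delta(t)=J_{0,t}[v^0+\delta\cdot h]f$, and put
\[
F(\delta)=\frac{\omega(w_\delta(n),w(n))}{\|w(s)\|^2}=\frac{\omega(w_\delta(s+\tau),w(s+\tau))}{\|w(s)\|^2}.
\]
Since $w_\delta(s)=w(s)$, Duhamel's expansion on $[s,s+\tau]$ bounds the derivatives of $F$. It also shows that the coefficient of $\delta_1^2$ is
\[
-\|w(s)\|^{-2}\int\alpha_s^2\re(T(f_\epsilon)w,w)\,dt+O(\tau^2Z^2).
\]
As $\re(T(f_\epsilon)w,w)\ge\|f_\epsilon w\|^2$, this coefficient has modulus $\gtrsim\tau Z^{-3}$ by \eqref{active}. This verifies (i).

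If $v^0+\delta\cdot h$ is within $\eta$ of a path in $\cB_s$, then \eqref{stab} gives $\|w_\delta(n)\|\le\vartheta\|w(s)\|+e^{CG}\eta$. Since $\|w(n)\|\le\|w(s)\|$ and $\|w(s)\|\ge e^{-G}$, we obtain (ii). Therefore $\PP(v\in\cB_s)\le1/H$, and we sum over the $O(Z^7)$ values of $s$. The verification of (i) and (ii) is deterministic and does not depend on the direction of time, so the last assertion follows as well.
\end{proof}

Next, a vector coming from the past is unlikely to be almost orthogonal, with respect to $\omega$, to a vector coming from the future.

\begin{Lemma}\label{L.glue}
Let $f,f'\in L^2_-$ be deterministic unit vectors, $0\le s\le n-1$, and $k\in\N$. Put $w=J_{0,s}f$ and $z=J_{n,s}f'$. Then
\[
\PP\Bigl(v\text{ is tame},\ \rho(w)\le k,\ \rho(z)\le k,\ |\omega(w,z)|\le e^{-C(\Upsilon+k)}\|w\|\|z\|\Bigr)\le e^{-k}/Z .
\]
\end{Lemma}

\begin{proof}
Consider a path $v^0$ in the event, and let $w_1=w/\|w\|$ and $z_1=z/\|z\|$. By \eqref{local}, the norms $\|\cdot\|_{H^2}+\|x\cdot\|$ of $w_1$ and $z_1$ are at most $K=Z\exp(Ck^{2/3})$. Note that $q\le K$. Let $\epsilon=K^{-C_2}$, where $C_2$ is a large absolute constant. The exponents $C$ in the error terms below do not depend on $C_2$.

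{\it Step 1: Two invariant potentials which connect $w_1$ to $z_1$.} The function
\[
I(p,\zeta)=\int w_1(x-p)e^{-i\zeta\cdot x}\,\overline{z_1(x)}\,dx,\qquad(p,\zeta)\in\R^4,
\]
satisfies $|I|\le1$ and $|\nabla I|\lesssim K$. By Plancherel's theorem, $\iint|I|^2=4\pi^2$ and $\iint(|p|^2+|\zeta|^2)|I|^2\lesssim K^2$. So half of the first integral comes from a ball of radius $CK$. In this ball, the set where $|\sigma p-p|\le2K^{-5}$ for some $\sigma\in\DD\setminus\{1\}$ has measure $O(1/K)$. Hence the ball contains a point $(p,\zeta)\in K^{-6}\mathbb Z^4$ such that
\begin{equation}\label{point}
|I(p,\zeta)|\gtrsim K^{-2},\qquad|\sigma p-p|\ge K^{-5}\quad\text{for }\sigma\in\DD\setminus\{1\}.
\end{equation}
For $\nu\in\{1/\epsilon,1/\epsilon+\pi/2\}$, set
\[
\tau=\frac{|p|^2}{4\nu},\qquad\xi=\frac p{2\tau},\qquad\xi'=\xi+\zeta,\qquad E_\xi(x)=\sum_{\sigma\in\DD}e^{i\sigma\xi\cdot x}.
\]
Then $K^{-11}\epsilon\le\tau\le K^3\epsilon$ and $|\xi|\le K^6/\epsilon$. Since $w_1,z_1\in L^2_-$, a change of variables gives
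\[
(e^{i\tau\Delta}(E_\xi w_1),E_{\xi'}z_1)=4q\sum_{\sigma\in\DD}\bigl(e^{i\tau\Delta}(e^{i\xi\cdot x}w_1),e^{i\sigma\xi'\cdot x}z_1\bigr).
\]
By Galilean invariance, $e^{i\tau\Delta}(e^{i\xi\cdot x}w_1)=e^{i\xi\cdot x-i\nu}w_1(x-p)+O_{L^2}(\tau K)$. For $\sigma\ne1$, we have $|\xi-\sigma\xi'|\gtrsim K^{-5}/\tau$, and we integrate by parts once. The same argument applies to $(-\xi,-\xi')$. Thus
\[
A_\pm:=(e^{i\tau\Delta}(E_{\pm\xi}w_1),E_{\pm\xi'}z_1)=4qe^{-i\nu}I(\pm p,\pm\zeta)+O(K^C\epsilon).
\]
Consider the form $(E_1,E_2)\mapsto\omega(e^{i\tau\Delta}(E_1w_1),E_2z_1)$ on real functions. Its complex bilinear extension takes the value $(A_+-\overline{A_-})/(2i)$ at $(E_\xi,E_{-\xi'})$. Replacing $\nu$ by $\nu+\pi/2$ reverses the relative sign of the two main terms. So for one of the two values of $\nu$, and for some $E_1\in\{\re E_\xi,\im E_\xi\}$ and $E_2\in\{\re E_{\xi'},\im E_{\xi'}\}$,
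\begin{equation}\label{connect}
|\omega(e^{i\tau\Delta}(E_1w_1),E_2z_1)|\gtrsim K^{-2}.
\end{equation}

{\it Step 2: Realizing the potentials by perturbations of $v^0$.} Let $t_1=s$, $t_2=s+\tau$, and $s'=t_2+\epsilon^3$. Consider the $16$ pairs
\[
h_j=\alpha\bigl((t-t_j)/\epsilon^3\bigr)g_j,\qquad g_j=\varsigma_jf_\epsilon(1\pm E_j),\qquad\varsigma_j\in\{1,i\},\quad j=1,2 .
\]
These functions are symmetric, and their time supports are disjoint. Put
\[
F(\delta)=\frac{\omega(J_{0,n}[v^0+\delta\cdot h]f,f')}{\|w\|\|z\|}=\omega\bigl(J_{s,s'}[v^0+\delta\cdot h]w_1,J_{s,s'}[v^0]z_1\bigr).
\]
The coefficient of $\delta_j^2$ in the propagator across $[t_j,t_j+\epsilon^3]$ is
\[
\int\alpha\bigl((t-t_j)/\epsilon^3\bigr)^2J_{t,t_j+\epsilon^3}\,(-iT(g_j))\,J_{t_j,t}\,dt+O(K^C\epsilon^6),
\]
and we have the identity $\sum_{\varsigma,\pm}\pm T(\varsigma f_\epsilon(1\pm E))=16f_\epsilon^2E$. We make three approximations:
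\begin{itemize}
\item On $[s,s']$, the operators $J_{t,t'}[v^0]$ differ from $e^{i(t'-t)\Delta}$ by $O(K^C\epsilon)$ in norm, and they move $w_1$ and $z_1$ by $O(K^C\epsilon)$.
\item We have $\|(1-f_\epsilon^2)w_1\|+\|(1-f_\epsilon^2)z_1\|\lesssim K^C\epsilon^{1/2}$. Here we use the trace inequality on the $q$ strips of width $2\epsilon$.
\item We have $\|(e^{it\Delta}-1)(E_1w_1)\|\lesssim K^C\epsilon$ for $|t|\le\epsilon^3$.
\end{itemize}
It follows that the corresponding signed sum of the $16$ coefficients of $\delta_1^2\delta_2^2$ in $F$ equals
\[
-256\,\epsilon^6\|\alpha\|_{L^2}^4\bigl(\omega(e^{i\tau\Delta}(E_1w_1),E_2z_1)+O(K^C\epsilon^{1/2})\bigr).
\]
By \eqref{connect}, one of these coefficients has modulus $\gtrsim\epsilon^6K^{-2}$.

{\it Step 3: Conclusion.} The pair $h$ selected in this way belongs to a deterministic list of at most $K^C$ pairs. For each pair on the list, let $\cB_h$ be the set of paths in the event for which it can be selected. We apply Lemma~\ref{L.anti} to $\cB_h$ with $H=m(K^{C'})$, where $C'$ is large. Note that $\log H\lesssim(\log Z)^{3/2}+k$. Condition (i) follows from Step~2 and Duhamel's expansion on $[s,s']$. For every path, $\omega(w,z)=\omega(J_{0,n}f,f')$. Also, the perturbation does not change $w$, and it changes $\|z\|$ by a bounded factor. Hence (ii) holds with $\vartheta=e^{-C(\Upsilon+k)}$, by \eqref{stab} and $e^{-G}\le\|w\|,\|z\|\le e^G$. The total probability is at most $K^C/H\le e^{-k}/Z$.
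\end{proof}

In the next statement, $\Upsilon(v)=\cG(v)^{2/3}+(\log Z(v))^{3/2}$ is computed on the whole time interval involved.

\begin{Lemma}\label{L.super}
Let $n,s\in\N$, and let $f\in L^2_-$ be a deterministic unit vector with $\rho(f)<\infty$. For every relaxed solution, and for every symmetric solution with a deterministic datum,
\begin{align}
\E\max\{-X(0,n),0\}&\le C\E\Upsilon(v),\label{neg}\\
\E X(0,2n)&\ge\E X(0,n)+\E X(n,2n)-C\E\Upsilon(v),\label{super}\\
\E\log\|J_{0,s+n}f\|&\ge\E X(s,s+n)-C\rho(f)-C\E\cG(v|_{[0,s]})-C\E\Upsilon(v),\label{vector}\\
\E\log\|J_{0,n}f\|&\ge\E\sup_{t\le n}\log\|J_{0,t}f\|-C\E\Upsilon(v).\label{noloss}
\end{align}
\end{Lemma}

\begin{proof}
On a given interval $[0,n]$, we apply Lemmas~\ref{L.loss} and~\ref{L.glue} to all vectors from $\cE\cup\{f\}$, all $k\in\N$, all $Z=e^l$ with integer $l\ge\log(\Theta+n)$, and all $G=2^jn$ with $1\le2^j\le CZ^2$. The probability that one of the exceptional events occurs at the level $l$ is $O(\Theta^2le^{-l})$. So the largest such level $l_*$ satisfies $\E l_*^{3/2}\lesssim(\log(\Theta+n))^{3/2}$. We use the first level exceeding both $l_*$ and $\log Z(v)$, together with the smallest admissible $G$ and $k$. This gives a random variable $\Xi\ge0$, with $\E\Xi\lesssim\E\Upsilon(v)$, such that for all $f_1,f_2\in\cE\cup\{f\}$,
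\begin{gather}
\sup_t\|J_{0,t}f_1\|\le e^\Xi\|J_{0,n}f_1\|,\qquad\sup_t\|J_{n,t}f_1\|\le e^\Xi\|J_{n,0}f_1\|,\label{as1}\\
|\omega(w,z)|\ge e^{-\Xi-C\rho(w)-C\rho(z)}\|w\|\|z\|,\qquad w=J_{0,s}f_1,\quad z=J_{n,s}f_2,\label{as2}
\end{gather}
where $s\le n-1$ is fixed in advance. Now \eqref{as1} implies \eqref{neg} and \eqref{noloss}. Together with Lemma~\ref{L.tan}, it also gives
\begin{equation}\label{as3}
\rho(J_{0,n}f_1)+\rho(J_{n,0}f_1)\lesssim\Xi+\Upsilon(v),\qquad f_1\in\cE .
\end{equation}

For \eqref{super}, choose $f_1,f_2\in\cE$ which maximize the norms of $w=J_{0,n}f_1$ and $z=J_{2n,n}f_2$. Since $\omega$ is conserved, $|\omega(w,z)|$ is a lower bound for both $\|J_{0,2n}f_1\|$ and $\|J_{2n,0}f_2\|$. We then use \eqref{as2} on $[0,2n]$ and \eqref{as3} on its two halves.

For \eqref{vector}, we argue in the same way with $w=J_{0,s}f$ and $z=J_{s+n,s}f_2$. In this case, $\log\|w\|\ge-\cG(v|_{[0,s]})$, and Lemma~\ref{L.tan} gives $\rho(w)\le\rho(f)+2\cG(v|_{[0,s]})+C\Upsilon(v)$.
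\end{proof}

\section{Proof of the finite-time criterion}\label{sec6}

Throughout this section, we assume the hypotheses of Theorem~\ref{T.crit}.

\subsection{The symmetric measure}

For a relaxed solution on $[0,n]$, \eqref{tail} and \eqref{crit} give $\E\Upsilon(v)\lesssim\Upsilon_n:=(Mn)^{2/3}+(\log(\Theta n))^{9/4}$. Let $x_n$ be the infimum of $\E X(0,n)$ over all relaxed solutions. This class is invariant under forward time shifts, so \eqref{super} gives $x_{2n}\ge2x_n-C\Upsilon_n$. We have $\sum_{j\ge0}2^{-j}\Upsilon_{2^jT_0}\lesssim\Upsilon_{T_0}$. Therefore, if $C_*$ is large, \eqref{crit} and \eqref{neg} imply
\begin{equation}\label{growth}
x_n\ge n,\qquad n=2^jT_0,\quad j\ge0 .
\end{equation}

The sublevel sets of $\Lambda$ are compact in $H^1$. By Lemma~\ref{L.mom}, the time averages of the laws of a solution with $\Lambda(u_0)<\infty$ are tight, and their limit points are invariant measures under which $\Lambda$ has all moments. Starting from $u_0=0$ and passing to an ergodic component, we obtain an ergodic measure $\mu_+$ with $\mu_+(L^2_+)=1$ and $\int\Lambda^3d\mu_+<\infty$. Let $\lambda_1$ be its top exponent. For $\mu_+$-almost every $v_0$, with $s=t_*(v_0)$, the variables $n^{-1}\log\|J_{s,s+n}\|$ converge almost surely to $\lambda_1+\lambda$. They are bounded in $L^2(\PP)$ by Lemma~\ref{L.mom}, and they dominate $n^{-1}X(s,s+n)$. Hence $\lambda_1\ge1-\lambda$ by \eqref{growth}.

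\subsection{The second measure}

In this subsection, constants may depend on the equation. We consider states $u=v+w$ with $v\in L^2_+$, $w\in L^2_-$, $\Lambda(u)<\infty$, and $0<\|w\|_Y<\infty$. Along a solution, $e^{\lambda t}w$ solves the equation of Lemma~\ref{L.tan} with $V_1=2|v|^2+|w|^2$ and $V_2=v^2$, so this set of states is preserved. For a constant $B\ge10$, define
\[
a=-\log\|w\|,\qquad b=\log\|w\|_Y,\qquad\rho=a+b,\qquad n=\max\{a,b\},\qquad\Psi=\max\{a,\ B\rho-a,\ 4Bb\}.
\]
Then $0\le n\le\Psi\le4Bn$. The second entry of $\Psi$ accounts for the states in which $w$ is poorly localized. For these, we wait until the damping has made $w$ much smaller, and only then use the instability.

\begin{Lemma}\label{L.drift}
There are constants $B,N,n_0,C$ and a measurable function $T=T(u)\in\N$ such that
\[
\E_u\Psi(u(T))\le\Psi(u)-\tfrac12\lambda T+C\Lambda(u)^C\one_{\{n(u)\le\max\{n_0,\Lambda(u)^N\}\}} .
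\]
\end{Lemma}

\begin{proof}
Let $\tilde v$ be the symmetric solution with the initial datum $v$ and the same noise. On $[0,T]$, put $\cG=\cG(u)+\cG(\tilde v)$ and $Z=Z(u)+Z(\tilde v)$. Primes denote values at time $T$. The $L^2$ estimate for $w$ and Lemma~\ref{L.tan} give
\begin{equation}\label{crude}
|a'-a|\le2\cG,\qquad\rho'\le\rho+2\cG+C(\log Z)^{3/2},\qquad b'\le(b-\lambda T)_++C(\log Z)^{3/2}.
\end{equation}
If $n\le\max\{n_0,\Lambda^N\}$, we take $T=1$, and the claim follows from \eqref{crude} and Lemma~\ref{L.mom}.

Otherwise, let $B=C_3/\varepsilon$ and $T=t_*(u)+2^jT_0$, where $\varepsilon n/2<2^jT_0\le\varepsilon n$. We first choose $N$ and $C_3$ large, then $\varepsilon$ small, and finally $n_0$ large. Since $\Lambda(u)\le n^{1/N}$, we have $T\le2\varepsilon n$, and Lemma~\ref{L.mom} gives $\E\cG^4\lesssim T^4$ with a constant independent of $\varepsilon$. We denote by $\err$ any nonnegative random variable whose expectation is $o(n)$ as $n\to\infty$, uniformly in $u$. By Lemma~\ref{L.mom}, the variables $(\log Z)^{3/2}$, $\Upsilon(\tilde v)$, and $\cG(\tilde v|_{[0,t_*(u)]})$ are of this type.

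Let $J=J[\tilde v]$ and $g=\log(\|J_{0,T}w\|/\|w\|)$. By \eqref{noloss}, \eqref{vector}, and \eqref{growth},
\begin{equation}\label{gbounds}
0\le\sup_{t\le T}\log\frac{\|J_{0,t}w\|}{\|w\|}\le g+\err,\qquad\E g\ge T-C\rho-o(n).
\end{equation}
For a small absolute constant $c_0$, let $\Omega_0=\{\cG\le c_0n,\ \log Z\le c_0n\}$, and put $\err_1=5B\cG\one_{\Omega_0^c}$. Then $\E\err_1\lesssim B\varepsilon^3T+o(n)$, and so $\E\err_1\le\lambda T/4$. We claim that
\begin{equation}\label{alt}
\Psi'\le\Psi+\err+\err_1+
\begin{cases}
\lambda T+\rho-g&\text{if $a\ge n/2$ and $\Psi\le a+2\lambda T$},\\
-\lambda T&\text{otherwise.}
\end{cases}
\end{equation}
In the first case, $B\rho\le\Psi+a\le3n$, and thus $\rho\le6T/C_3$. So the lemma follows from \eqref{alt} and \eqref{gbounds}.

Outside $\Omega_0$, \eqref{alt} follows from \eqref{crude}, since $g\le\cG$ and $T\le\cG$. We now work on $\Omega_0$. By \eqref{crude} and $\Psi\ge\lambda T$, we always have $4Bb'\le\Psi-\lambda T+\err$. If $a<n/2$, then $\Psi=4Bn$, while the first two entries of $\Psi'$ are at most $3Bn+\err$. This gives \eqref{alt}.

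Suppose that $a\ge n/2$. The function $y=e^{\lambda t}(u-\tilde v)$ has the initial value $w$. It solves \eqref{lin} along $\tilde v$ up to an error $O((|u|+|\tilde v|)|u-\tilde v||y|)$. We have $\|y\|\le e^{C\cG-a}$ and $\|u-\tilde v\|_{L^\infty}\lesssim(Z\|y\|)^{1/2}$. Hence, if $c_0$ is small,
\[
\|y(t)-J_{0,t}w\|\lesssim Z^{1/2}e^{C\cG-3a/2},\qquad\text{and so}\qquad\|y(t)-J_{0,t}w\|\le\tfrac12\|J_{0,t}w\| .
\]
Projecting onto $L^2_-$, we see that $e^{\lambda t}\|w(t)\|$ is comparable to $\|J_{0,t}w\|$. By Lemma~\ref{L.tan} and \eqref{gbounds},
\[
a'=a+\lambda T-g+O(1),\qquad a'\ge0,\qquad g\ge-\err,\qquad\rho'\le(\rho-g)_++\err .
\]
Consequently, $B\rho'-a'\le\err$ if $g\ge\rho$, and $B\rho'-a'\le B\rho-a-\lambda T+\err$ if $g<\rho$.

If $\Psi>a+2\lambda T$, then also $a'\le\Psi-\lambda T+\err$, and \eqref{alt} holds. If $\Psi\le a+2\lambda T$, then $b=\rho-a<0$, so $b'\le\err$. When $g\ge\rho$, we then get $\Psi'\le a'+\err$. When $g<\rho$, we get $\Psi'\le\Psi+\lambda T+\err$. Each of these bounds implies \eqref{alt}.
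\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.crit}]
It remains to construct $\mu_-$. Start from $u_0\in\cE$, and define integer stopping times by $s_0=0$ and $s_{j+1}=s_j+T(u(s_j))$. For $t\in\N$, we sum the inequality of Lemma~\ref{L.drift} over the indices with $s_j<t$, using the strong Markov property. Since $\Psi\ge0$ and $a\le n$, we obtain
\[
\tfrac12\lambda t\le\Psi(u_0)+C\sum_{s=0}^{t-1}\E\Bigl[\Lambda(u(s))^C\,;\ \|w(s)\|\ge\exp\bigl(-n_0-\Lambda(u(s))^N\bigr)\Bigr].
\]
All moments of $\Lambda(u(s))$ are bounded uniformly in $s$. Hence there is $\eta>0$ such that
\[
\limsup_{t\to\infty}\frac1t\sum_{s=0}^{t-1}\PP(\|w(s)\|\ge\eta)>0 .
\]
On $[s,s+1]$, the function $\log\|w\|$ varies by at most $\cG(u|_{[s,s+1]})$, whose expectation is bounded. After decreasing $\eta$, we may thus replace the sum by an integral. So a limit point $\mu$ of the time-averaged laws gives positive mass to the closed set $\{\|w\|\ge\eta\}$. The measure $\mu$ is invariant and carried by $\{\Lambda<\infty\}$. It therefore has an ergodic component $\mu_-$, carried by the same set, with $\mu_-(L^2_+)<1$. Since $L^2_+$ is preserved by the flow, $\mu_-(L^2_+)=0$.
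\end{proof}

\section{Proof of the amplification lemma}\label{sec7}

Fix a large even integer $A$, and let $L\to\infty$. Exponents denoted by $C$ do not depend on $A$, while implicit constants may. Set
\[
\lambda=L^{-4},\quad\ell=L^A,\quad k=\ell^{3/2},\quad\kappa=\ell^A,\quad R=\kappa^A,\quad q=\kappa R,\quad\varepsilon_0=1/R,\quad y_1=k/\lambda^2 .
\]
We write $y=r-R$ and $S=\sqrt2\sin q\theta$. The angular averages of $S^2$ and $S^4$ are $1$ and $3/2$. Let $\chi$ be a real function of Gevrey class $2$, supported in $(-1,1)$, with $\int\chi^2=1$. The noise profile is
\[
\phi=a(y)e^{iky}S(\theta),\qquad a(y)=(2k/\ell)^{1/2}\chi(y/\ell).
\]
A \emph{packet} is the $L^2$ normalization of a function
\[
e^{i(ky+\alpha)}\chi\bigl((y-y_0)/\ell^{1/4}\bigr)\cos\bigl(\xi(y-y_0)\bigr)\cos q\theta,\qquad y_0\in[0,y_1],\quad\xi\in[1,L],\quad\alpha\in[0,2\pi].
\]
Taking the three parameters on a grid, we obtain a set $\cE$ of at most $R^C$ packets such that every packet is within $1/10$ of $\cE$ in $L^2$. The packets and $\phi$ are supported in $|x|\le2R$, and their $H^j$ norms are at most $(R^Cj^2)^{j+1}$. So their $Y$ norms are at most $m(R^C)$, and Assumptions~\ref{A} hold with $\Theta=\exp((\log L)^2)$.

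\subsection{The envelope}

Let $d\beta=e^{i(k^2+\kappa^2)t}d\beta^0$, which defines another complex Brownian motion. Define $g(t,y)$ by
\begin{equation}\label{env}
dg+\bigl(2k\partial_yg+\lambda g+\tfrac32i|g|^2g\bigr)dt=a(y)\,d\beta,\qquad g(0)=0 .
\end{equation}
Note that $g=0$ for $y\le-\ell$.

\begin{Lemma}\label{L.env}
For each fixed $p\ge1$, all large $L$, and all $t\ge0$, $y\ge-\ell$,
\begin{equation}\label{gmom}
\E\bigl(|g|^p+|\lambda\ell\,\partial_yg|^p\bigr)\lesssim_pe^{-\lambda y/(2k)},\qquad\E\sup_y|g|^2\lesssim L^{1/10}.
\end{equation}
For $t_0\ge\lambda^{-2}$, the following statements hold with probability $1-o(1)$, uniformly in $t_0$.\\
a) The maximum $2\gamma$ of $|g|^2$ on $[t_0,t_0+L]\times\R$ is attained at a point $(t_0,y_*)$ with $2\ell\le y_*\le y_1/2$, and $\log L\le\gamma\le L^{1/8}$.\\
b) We have $\|\partial_yg(t_0)\|_{L^2(\R)}\le\ell^{-1/5}$.\\
c) We have $|g(t,y)-g(s,y)|\le\ell^C|t-s|^{1/4}$ for $s,t\in[t_0,t_0+L]$ and $y\le y_1$.
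\end{Lemma}

\begin{proof}
Along each characteristic, $g_z(t)=g(t,z+2kt)$ solves a stochastic ordinary differential equation. The noise acts only during the passage through $[-\ell,\ell]$, which takes time $\ell/k=\ell^{-1/2}$, and $\int a^2dt=1$ over a full passage. The process $g_z\exp(\lambda t+\frac32i\int|g_z|^2)$ is a conformal martingale with deterministic quadratic variation. This has two consequences. First,
\[
\PP\bigl(\sup_t|g_z|^2>x\bigr)\le2\exp(-e^{-2\lambda}x).
\]
Second, at a time $\tau$ after a full passage, $|g_z|^2$ is an exponential variable with mean at least $e^{-2\lambda(\tau+1)}$. Characteristics at distance at least $2\ell$ use disjoint time intervals of the noise, so they are independent.

By the variational equation and the tail bound, the supremum of $\ell|\partial_zg_z|$ during the passage has bounded moments. After the passage, the evolution is explicit: for $y\ge\ell$,
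\begin{equation}\label{explicit}
g(t+\tau,y+2k\tau)=e^{-\lambda\tau}g(t,y)\exp\Bigl(-\frac{3i}2|g(t,y)|^2\,\frac{1-e^{-2\lambda\tau}}{2\lambda}\Bigr).
\end{equation}
This gives the first bound in \eqref{gmom}. It also shows that $\ell\sup_t|\partial_z|g_z||$ has bounded moments. Now we use $\sup|g|^p\le p\int|g|^{p-1}|\partial_yg|$ with a large $p$. We obtain the second bound in \eqref{gmom}, as well as
\begin{equation}\label{far}
\E\sup_{y\ge y_1/2}|g|^2\lesssim e^{-L}.
\end{equation}
Statement (b) follows from $\E\int|\partial_yg|^2dy\lesssim L^C\ell^{-1/2}$. The increments of $g$ have $L^p(\PP)$ norms at most $\ell^C(|t-s|^{1/2}+|y-y'|)$, so (c) follows from Kolmogorov's criterion.

We turn to (a). The variables $|g(t_0,2j\ell)|^2$ with $1\le j\le\ell^{1/2}L^3$ are independent and exponential, with means at least $1-3/L$. Their maximum exceeds $\log(\ell^{1/2}L^{5/2})$ with probability $1-o(1)$. Next, consider the characteristics which lie in $[-\ell-2kL,2\ell]$ at time $t_0$. A grid of mesh $\ell L^{-1/2}$ contains $O(\ell^{1/2}L^{3/2})$ of them. With probability $1-o(1)$, we have $\sup_t|g_z|^2\le\log(\ell^{1/2}L^2)$ on the grid. By the moment bound for $\partial_z|g_z|$, with probability $1-o(1)$ the function $\sup_t|g_z|$ oscillates by at most $L^{-1/4}$ on every cell. So these characteristics stay below the maximum found above. On the characteristics to their left, $g$ vanishes during $[t_0,t_0+L]$. On those to their right, $|g|$ decreases. Together with \eqref{gmom} and \eqref{far}, this proves (a).
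\end{proof}

\subsection{Approximation of symmetric solutions}

\begin{Lemma}\label{L.app}
Let $v$ be a symmetric solution with a deterministic datum $v_0$, and let $v_a=e^{i(ky-(k^2+\kappa^2)t)}gS$. Then $\E\|v(t)-v_a(t)\|_{L^\infty}^2\lesssim\ell^{-1/4}$ for $t\ge t_*(v_0)$.
\end{Lemma}

\begin{proof}
Write $\av f=(2\pi R)^{-1}\int_{\R^2}f\,dx$. We call a process \emph{negligible}, and denote it by $\err$, if
\[
\E|\err(t)|\lesssim L^C\ell^{-1/2}+e^{-\lambda t/2}(R\Lambda(v_0))^C .
\]
For $t\ge t_*(v_0)$, the second term is smaller than the first. The local martingales below are martingales by Lemma~\ref{L.mom} and \eqref{gmom}, so we only record drifts.

We apply It\^o's formula successively to $\av{|v|^2}$, $\av{|\nabla v|^2+\frac12|v|^4}$, and $\av{\jp y|v|^2}$. Their sum $\mathcal N$ satisfies $\E\mathcal N\lesssim\kappa^C+e^{-\lambda t/2}(R\Lambda(v_0))^C$. Together with \eqref{gmom}, this shows that the following are negligible for each fixed $p\ge1$:
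\begin{equation}\label{negl}
\frac{\kappa^C}R\bigl(\mathcal N+\av{\jp y^2|g|^p}\bigr),\qquad\frac{\ell^C}{\kappa^2}\av{|g|^p},\qquad
L^C\av{(1+|g|)^p(|g_y|^2+|g_y|^4)},\qquad L^C\av{|g|^p\one_{|g|>L}} .
\end{equation}
The first type covers all the errors due to curvature and all the It\^o corrections due to $\Phi_0$.

{\it Step 1: Removing the carrier wave.} Let $\psi$ be a smooth radial function with $\psi=y$ for $r\ge R/2$ and $|\nabla^j\psi|\lesssim R^{1-j}$ for $j\ge1$. Then $U=e^{-ik\psi+i(k^2+\kappa^2)t}v$ satisfies, apart from the noise $\Phi_0$,
\[
dU=\bigl(i(\Delta+\kappa^2)U-k(2\nabla\psi\cdot\nabla+\Delta\psi)U+ik^2(1-|\nabla\psi|^2)U-i|U|^2U-\lambda U\bigr)dt+aS\,d\beta .
\]
Write $U=F(r)S+U_\perp$, where $U_\perp$ contains the modes $\sin jq\theta$ with $j\ge3$. Put
\[
\cK=\av{|\nabla U|^2-\kappa^2|U|^2},\qquad\cK_+=\cK+18\kappa^2R^{-1}\av{|y||U|^2}=\cK+\err .
\]
Since $q^2/r^2\ge\kappa^2(1-2|y|/R)$, we have
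\begin{equation}\label{coerc}
\cK_+\gtrsim\av{|\partial_rF|^2+\one_{r\le R/2}\,q^2r^{-2}|F|^2+|\nabla U_\perp|^2+\kappa^2|U_\perp|^2}.
\end{equation}
We further set
\[
V=U-gS,\qquad\sigma=|U|^2-|g|^2S^2,\qquad Q=\cK_++\tfrac12\av{\sigma^2},\qquad\mathcal Z=\av{\one_{|y|\le\ell}|V|^2}.
\]
We repeatedly use the pointwise bound $|U|^2+|V|^2\lesssim|\sigma|+|g|^2$, Young's inequality, \eqref{coerc}, and \eqref{negl}.

{\it Step 2: The modulated energy.} Let
\[
\cH=\cK+\av{\tfrac12|U|^4-\tfrac32|g|^2|U|^2+\tfrac34|g|^4}
=\cK+\tfrac12\av{\sigma^2}+\av{|g|^2(S^2-\tfrac32)|U|^2}.
\]
The function $S^3-\frac32S$ is orthogonal to $S$. So the last term is $O(\av{|g|^4|U|^2}^{1/2}\av{|U_\perp|^2}^{1/2})$, and
\begin{equation}\label{HQ}
|\cH-Q|\le\lambda Q+\err .
\end{equation}
The terms $i(\Delta+\kappa^2)U-i|U|^2U$ conserve $\cK+\frac12\av{|U|^4}$. The transport terms for $U$ and $g$, together with the potential $k^2(1-|\nabla\psi|^2)$, conserve $\cH$ up to terms containing $\nabla^2\psi$ or $\nabla^3\psi$, which are negligible. The It\^o correction to $\cK$ is $\av{|\nabla(aS)|^2-\kappa^2a^2S^2}\lesssim k/\ell^2$, which is negligible as well. Thus the drift of $\cH$ equals
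\[
-4\lambda\cH+2\lambda\cK-3\av{\partial_y|g|^2\im(\bar U\partial_rU)}+\av{a^2\bigl(2S^2|U|^2-\tfrac32|U+gS|^2+3|g|^2\bigr)}+\err .
\]
The third term is at most $\lambda^2Q+\err$. In the fourth one, we substitute $U=gS+V$ and average over $\theta$. The terms without $V$ cancel, and what remains is
\[
\av{a^2\bigl(4(S^3-\tfrac32S)\re(\bar gU_\perp)+(2S^2-\tfrac32)|V|^2\bigr)}\le\lambda^2Q+C\frac k\ell\mathcal Z+\err .
\]
Using \eqref{HQ}, we conclude that
\begin{equation}\label{dH}
\operatorname{drift}\cH\le-(2\lambda-C\lambda^2)Q+C\frac k\ell\mathcal Z+\err .
\end{equation}

{\it Step 3: The source region.} The function $gS$ solves the equation for $U$ up to the residual
\[
-ir^{-1}\partial_r(r\partial_rg)S+i|g|^2g(S^3-\tfrac32S)+O(\kappa^2\jp y|g|/R).
\]
In particular, the noise $aS\,d\beta$ cancels in the equation for $V$. Let $\zeta(y)$ be a Lipschitz function with values in $[0,1]$ which is constant for $y\le-\ell$. We integrate the first term of the residual by parts, and we use the orthogonality of the second one to $S$. This gives
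\begin{align*}
\operatorname{drift}\av{\zeta|V|^2}\le{}&-2\lambda\av{\zeta|V|^2}+2k\av{\zeta'|V|^2}+C\av{\zeta|\sigma||g||V|+\zeta|g|^3|U_\perp|}\\
&+C\av{(|\zeta'||V|+|g_y|)(|\partial_rU|+|g_y|)}+\err .
\end{align*}
On the set $\{|g|>L\}$, we use $|\sigma||g||V|\le\lambda^2\sigma^2+L^C|g|^4$. Elsewhere, we bound $|g|$ by $L$.

First, let $\zeta=1$ for $y\le-\ell$ and $\zeta=0$ for $y\ge\ell$, with $\zeta$ linear in between. Put $\mathcal W=\av{\zeta|V|^2}$. Then $2k\av{\zeta'|V|^2}=-(k/\ell)\mathcal Z$, and $\zeta g$ is supported in $|y|\le\ell$. Since $k/\ell=\ell^{1/2}\gg L^C$,
\[
\operatorname{drift}\mathcal W\le-2\lambda\mathcal W-\frac k{2\ell}\mathcal Z+C\lambda^2Q+\err .
\]
Combining this with \eqref{dH} and \eqref{HQ}, we get, for a suitable constant $C'$,
\[
\operatorname{drift}(\cH+C'\mathcal W)\le-\lambda(\cH+C'\mathcal W)+\err .
\]
By Gronwall's lemma and \eqref{HQ}, $Q$ is negligible. Next, we take $\zeta=1$. Then $\operatorname{drift}\av{|V|^2}\le-\lambda\av{|V|^2}+L^CQ+\err$, so $\av{|V|^2}$ is negligible too.

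{\it Step 4: The uniform norm.} We have $|v-v_a|=|(F-g)S+U_\perp|$. By \eqref{coerc} and the one-dimensional Sobolev inequality,
\[
\sup_{r\ge R/2}|F-g|^2\lesssim\av{|V|^2+|g_y|^2}+\cK_+,\qquad\sup_{r\le R/2}|F|^2\le2\int_0^{R/2}|F||\partial_rF|\,dr\lesssim\cK_+ .
\]
Restrict $U_\perp$ to the sector $0<\theta<\pi/q$, on whose boundary it vanishes, and extend it by zero. The squared $H^1$ norm of this function is $O(\cK_+/\kappa)$, and its Lipschitz constant is $O(k\|v\|_m)$. So \eqref{BG} gives
\[
\|U_\perp\|_{L^\infty}^2\lesssim\kappa^{-1}\cK_+\log(2+\kappa^2\|v\|_m)+\kappa^{-2}.
\]
Let $t\ge t_*(v_0)$. By \eqref{tail}, the logarithm is $O((\log\Theta)^{3/2})$ outside an event whose probability is any prescribed negative power of $\Theta$. On that event, we use the Cauchy--Schwarz inequality and Lemma~\ref{L.mom}. Hence $\E\|U_\perp\|^2_{L^\infty}\lesssim\kappa^{-1/2}$. Since $L^C\ell^{-1/2}\le\ell^{-1/4}$ for large $A$, the lemma follows.
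\end{proof}

\subsection{Proof of Lemma~\ref{L.amp}}

Let $v$ be as in Lemma~\ref{L.app}, and let $t_0\ge t_*(v_0)$. That lemma and \eqref{gmom} give $\E\|v(t_0)\|_{L^\infty}^2\lesssim L^{1/10}$, which implies the first assertion. Put $\tilde v=v_a\one_{y\le y_1}$, and let $\tilde J=J[\tilde v]$, acting on $L^2_-$. By Lemmas~\ref{L.env} and~\ref{L.app} and by \eqref{far}, with probability $1-o(1)$ the statements (a)--(c) hold and
\begin{equation}\label{close}
\int_{t_0}^{t_0+L}\|v-\tilde v\|_{L^\infty}\bigl(\|v\|_{L^\infty}+\|\tilde v\|_{L^\infty}\bigr)dt\le\frac1L .
\end{equation}
We work on this event. The errors are only polynomially small, whereas the growth is exponential in $L$. We therefore need upper and lower bounds with exactly the same rate.

{\it Step 1: The upper bound.} We claim that
\begin{equation}\label{upper}
\|\tilde J_{s,t}\|_{L^2_-\to L^2_-}\le2e^{\gamma|t-s|},\qquad s,t\in[t_0,t_0+L].
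\end{equation}
Write $\tilde v^2=e^{-2i\kappa^2t}c(t,y)S^2$, where $|c|\le2\gamma$ and $c=0$ for $|y|>y_1$. Let $\tau=1/\kappa$ and $H_0=-\Delta$. We integrate \eqref{mass} over $[s,s+\tau]$, replacing $c(t)$ by $c(s)$ and $w(t)$ by its free evolution. By (c), the resulting error is $O(\tau\kappa^{-1/5})\|w(s)\|^2$. Up to this error, the change of $\|w\|^2$ has modulus at most $2|\mathsf b(w(s),w(s))|$, where
\[
\mathsf b(f,f')=\int_0^\tau\!\!\int e^{2i\kappa^2t}\,\overline{c(s,y)}\,S^2\,(e^{-itH_0}f)(e^{-itH_0}f')\,dx\,dt .
\]
Let $\Pi$ be the projection onto the mode $\cos q\theta$, and let $P=(1-\Pi)\one_{H_0\le4\kappa^2}$. We decompose $w(s)=w_1+w_2+w_3$ with $w_1=\Pi w(s)$ and $w_2=Pw(s)$. The angular average of $2S^2\cos^2q\theta$ is $1/2$, and so
\[
|\mathsf b(w_1,w_1)|\le\gamma\tau\|w(s)\|^2 .
\]

The part $w_2$ hardly reaches the ring. Let $\zeta(y)$ be a cutoff with bounded derivatives which equals $1$ for $|y|\le y_1$ and $0$ for $|y|\ge2y_1$. On the range of $1-\Pi$ in $L^2_-$, the operator $H_1=H_0+8\kappa^2\one_{|y|>2y_1}$ is bounded below by $8\kappa^2$, because $9q^2/r^2\ge8\kappa^2$ for $|y|\le2y_1$. The identity $H_1\zeta P=\zeta PH_0P+[H_0,\zeta]P$ gives $8\kappa^2\|\zeta P\|\le4\kappa^2\|\zeta P\|+C\kappa$. Hence $\|\zeta P\|\lesssim1/\kappa$, and the terms containing $w_2$ are $O(\gamma\tau/\kappa)\|w(s)\|^2$.

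The terms containing $w_3$ are nonresonant. Let $H_2=H_0-2\kappa^2$, restricted to the spectral subspace $\{H_0>4\kappa^2\}$, and let $\mathsf M=\one_{H_0>4\kappa^2}\,\bar cS^2$. The operator $\mathsf X=\int_0^\infty e^{-tH_2}\mathsf Me^{-tH_0}dt$ has norm at most $2\gamma/\kappa^2$ and solves the Sylvester equation $H_2\mathsf X+\mathsf XH_0=\mathsf M$ (a related argument is used in \cite{LLS1}). Therefore
\[
\int_0^\tau e^{-itH_2}\mathsf Me^{-itH_0}dt=i\bigl(e^{-i\tau H_2}\mathsf Xe^{-i\tau H_0}-\mathsf X\bigr),
\]
and these terms are $O(\gamma\tau/\kappa)\|w(s)\|^2$ as well. So over each step, in either direction of time, $\|w\|^2$ grows at most by the factor $1+2\gamma\tau+O(\tau\kappa^{-1/5})$. This proves \eqref{upper}. By \eqref{close}, Duhamel's formula, and Gronwall's lemma, we deduce that
\begin{equation}\label{compare}
\|J_{s,t}[v]-\tilde J_{s,t}\|_{L^2_-\to L^2_-}\lesssim L^{-1}e^{\gamma|t-s|}.
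\end{equation}

{\it Step 2: A growing packet.} Write $g(t_0,y_*)=\sqrt{2\gamma}\,e^{i\alpha}$. For $0\le t\le L$, put $z=y-y_*-2kt$ and
\[
g_0=\sqrt{2\gamma}\,e^{i\alpha-3i\gamma t},\qquad
b_\pm=e^{i\alpha-3i\gamma t}e^{\pm(\gamma t-i\pi/4)}\chi(z/\ell^{1/4})\cos(\sqrt\gamma z).
\]
By \eqref{explicit} and (b), on the support of $b_\pm$ we have
\[
|g(t_0+t,y)-g_0|\lesssim\gamma^{3/2}\bigl(\lambda L^2+L\ell^{1/8-1/5}\bigr)\lesssim\gamma^{3/2}L^{-2}.
\]
A direct computation shows that, apart from the terms in which $\partial_y^2$ differentiates $\chi$,
\[
(\partial_t+2k\partial_y)b_\pm=i\partial_y^2b_\pm-\tfrac i2\bigl(2|g_0|^2b_\pm+g_0^2\bar b_\pm\bigr).
\]
Let $c_j=\sqrt2\cos jq\theta$, so that $S^2c_1=\frac12(c_1-c_3)$. Define
\[
w_\pm(t_0+t)=e^{i(ky-(k^2+\kappa^2)(t_0+t))}\Bigl(b_\pm c_1+\frac{2|g_0|^2b_\pm+g_0^2\bar b_\pm}{16\kappa^2}\,c_3\Bigr).
\]
We insert $w_\pm$ into \eqref{lin} along $\tilde v$. The leading terms proportional to $c_1$ cancel by the equation for $b_\pm$. Those proportional to $c_3$ cancel because $\Delta+\kappa^2$ acts on that mode as $-8\kappa^2$ to leading order. The remaining terms come from $g-g_0$, from the derivatives of $\chi$, from the second summand of $w_\pm$, and from the curvature. Relative to $\|w_\pm\|$, their $L^2$ norm is
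\[
O\bigl(\gamma^2L^{-2}+\gamma^{1/2}\ell^{-1/4}+\ell^C\kappa^{-2}+\kappa^CR^{-1}\bigr)=O(L^{-3/2}).
\]
Moreover, $\|w_\pm(t_0+t)\|=(1+o(1))e^{\pm\gamma t}\|w_\pm(t_0)\|$. Duhamel's formula and \eqref{upper} now give
\[
\|\tilde J_{t_0,t_0+L}w_+(t_0)\|\ge(1-o(1))e^{\gamma L}\|w_+(t_0)\|,\qquad
\|\tilde J_{t_0+L,t_0}w_-(t_0+L)\|\ge(1-o(1))e^{\gamma L}\|w_-(t_0+L)\| .
\]
After normalization, $w_+(t_0)$ and $w_-(t_0+L)$ are within $o(1)$ of packets, and thus within $1/10+o(1)$ of $\cE$. By \eqref{upper} and \eqref{compare},
\[
X(t_0,t_0+L)\ge\gamma L+\log\bigl(\tfrac45-o(1)\bigr)\ge10L ,
\]
since $\gamma\ge\log L$. This holds with probability $1-o(1)$, uniformly in $v_0$ and $t_0\ge t_*(v_0)$. The proof of Lemma~\ref{L.amp}, and with it that of Theorem~\ref{T.main}, is complete.\qed

\end{document}
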